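\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coroll}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Ass}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gs}{\operatorname{guess}}
\newcommand{\ag}{\operatorname{agr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Cout}{C_{\mathrm{out}}}

\begin{document}

\title{\textsc{Capacity-achieving list recovery\\ under quantum side information}}
\author{Claude}
\date{Autonomous unpublished manuscript}
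\maketitle

\begin{abstract}
We construct error-correcting codes that attain the list recovery capacity when the received word is replaced by an arbitrary quantum state. For every rate $R$, every $\varepsilon>0$ and every input list size $\ell$, we give an explicit family over a constant alphabet with the following property. If a quantum system lets its holder list $\ell$ candidates that contain a random symbol of the codeword with probability $R+\varepsilon$, then it lets her guess the entire codeword with constant probability. The constant depends neither on the block length nor on the dimension of the system. The threshold $R$ is optimal, and it replaces the Johnson threshold $\sqrt{\ell R}$ given by the leftover hash lemma. The improvement is new already for list decoding, where $\ell=1$. We deduce quantum-proof condensers whose rate does not depend on the output entropy, and a lower bound on quantum storage that is tight up to a constant number of qubits. The codes are built from short hashed parity checks on a high-dimensional expander.
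\end{abstract}

\section{Introduction}

List decoding asks how much is known about a codeword once a small fraction of its symbols is known. In the more general problem of list recovery, one receives $\ell$ candidates for each symbol and looks for all codewords that match a candidate in a fraction $\alpha$ of the positions. A code of rate $R$ can keep the number of such codewords bounded only if $\alpha\ge R$. Over large alphabets, random codes do so for every $\alpha>R$ \citep{zp81}. This trade-off is known as the list recovery capacity.

Explicit codes attaining capacity were found by \citet{gr08}, and constant output lists were obtained for them by \citet{krsw18}. Recent constructions over constant alphabets include those of \citet{st25}, \citet{js25} and \citet{ggh26}. Much of the interest in such codes comes from pseudorandomness, where they act as randomness condensers and as components of extractors \citep{tre01,guv09}. There the received word is the knowledge of an adversary, and the property in use is the contrapositive: if the codeword is hard to guess, then so is a random symbol of it.

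In quantum cryptography this knowledge is a quantum state. The adversary may have a good measurement for every position, while no two of these measurements can be performed together. There is then no received word to decode, and the classical guarantee does not apply. The difficulty is real, since some classical extractors and condensers fail against quantum memory \citep{gkkrw07}. \citet{bfs17} ask to what extent condensers are quantum-proof. A general positive answer, with a loss in entropy, was announced by \citet{ccvw16} and later withdrawn.

In this paper we settle the existence question for codes of constant rate: \emph{quantum side information does not change the list recovery capacity}. We construct explicit codes of rate $R$, over an alphabet of constant size, for which agreement $R+\varepsilon$ with quantum lists of size $\ell$ implies that the whole codeword can be guessed with probability at least a positive constant.

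The proof rests on two arguments that do not need the measurements to commute. The first treats a code of rate close to one. After guessing the symbols on one face of a high-dimensional expander, the adversary knows a hash of every symbol in the link of that face. She can then read many of these symbols in sequence, at a cost per symbol that does not involve $\ell$. The second argument treats a code of constant length in which any $b$ symbols determine the message. An inclusion--exclusion formula for long products of measurement operators shows that agreement $b$ suffices there as well. The transformation of \citet{ael95} joins the two parts.

Several techniques are known to be secure against quantum side information. The leftover hash lemma \citep{ren05,tssr11} applies to any code of large distance, but it stops at the Johnson threshold $\alpha=\sqrt{\ell R}$. Extractors with one output bit are quantum-proof \citep{kt08}, which gives storage bounds for binary list-decodable codes \citep{dv10}; the extension to longer outputs loses a factor that grows with the alphabet \citep{bfs17}. Min-entropy sampling \citep{kr11} concerns sources whose entropy is proportional to their length, so it yields a guessing probability that is exponentially small in the block length. Quantum-proof extractors with short seeds \citep{dpvr12,cw26}, viewed as codes, have vanishing rate. To our knowledge, no infinite family of codes of constant rate was known to pass the Johnson threshold with a constant guessing probability. List recovery of \emph{quantum} codes, studied for instance by \citet{jm26}, is a different problem: here the code is classical and the side information is quantum.

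Our construction also borrows from classical coding theory. Guessing a few symbols and using them to prune the other lists is a device found in \citet{hrw17} and \citet{krsw18}. High-dimensional expanders were brought to list decoding by \citet{dhklt19}. The passage from high rate to capacity through the Alon--Edmonds--Luby transformation is used by \citet{gr08} and \citet{hw15}. All of these analyses work with one fixed collection of lists, which a quantum adversary need not possess.

Section \ref{sec:res} defines the problem and states the main theorem. Section \ref{sec:setup} describes the codes, and Section \ref{sec:rec} gives the results on which the theorem rests, together with its consequences. The constants are chosen in Section \ref{sec:par}, and Section \ref{sec:concl} concludes. Proofs are collected in Appendix \ref{app}.

\subsection*{Notation}

We write $[n]=\{1,\ldots,n\}$, and $\log$ is in base $2$. The rate of a code $C\subseteq\Sigma^n$ is $\log|C|/(n\log|\Sigma|)$. A family of $\F_2$-linear codes is explicit if generator matrices can be computed in time polynomial in $n$. Hilbert spaces have finite but arbitrary dimension. For self-adjoint operators, $X\preceq Y$ means that $Y-X$ is positive semidefinite, and $\one[X\ge c]$ is the spectral projection of $X$ on $[c,\infty)$. The trace norm is $\Vert\cdot\Vert_1$.

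Two random variables $U,V$ have \emph{maximal correlation} at most $\lambda$ if $\Var(\E[g(U)\mid V])\le\lambda^2\Var(g(U))$ for every real function $g$. This condition is symmetric in $U$ and $V$. Applied to each coordinate, it gives
\begin{equation}\label{eq:mix}
\E\big\Vert \E[g(U)\mid V]-\E g(U)\big\Vert^2\le\lambda^2\,\E\Vert g(U)\Vert^2
\end{equation}
for every function $g$ with values in a Hilbert space.

\section{Main results}\label{sec:res}

Let $C\subseteq\Sigma^n$ be a code. A random codeword, together with quantum side information on a Hilbert space $\mathcal H$, is described by an \emph{ensemble} $\rho=(\rho_x)_{x\in C}$. This is a family of positive semidefinite operators on $\mathcal H$ with $\sum_x\tr\rho_x=1$, where $\tr\rho_x$ is the probability of $x$. The best probability of guessing the codeword is
\[
\gs(\rho)=\max\Big\{\sum_{x\in C}\tr(\rho_xE_x)\;:\;E_x\succeq0,\ \sum_{x\in C}E_x\preceq I\Big\},
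\]
and $-\log\gs(\rho)$ is the conditional min-entropy.

For $\ell\ge1$, an \emph{$\ell$-list} over $\Sigma$ is a family of operators $(Q_y)_{y\in\Sigma}$ such that
\[
0\preceq Q_y\preceq I,\qquad \sum_{y\in\Sigma}Q_y\preceq\ell I .
\]
The guiding example is a measurement whose outcome is a set of at most $\ell$ symbols, with $Q_y$ the event that $y$ belongs to the set. Suppose that an $\ell$-list $(Q_{i,y})_y$ is given for each position $i\in[n]$, with no relation assumed between different positions. The \emph{agreement} of these lists with $\rho$ is
\[
\ag(\rho,Q)=\sum_{x\in C}\tr(\rho_x\overline Q_x),\qquad \overline Q_x=\frac1n\sum_{i=1}^nQ_{i,x_i}.
\]
In the example, it is the probability that the set produced for a random position contains the correct symbol.

\begin{Def}\label{def:qp}
The code $C$ is \emph{$(\alpha,\ell,L)$-quantum-proof} if, for every $\mathcal H$, every ensemble $\rho$ and all $\ell$-lists,
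\[
\ag(\rho,Q)\ge\alpha\quad\Longrightarrow\quad\gs(\rho)\ge 1/L .
\]
\end{Def}

When $\dim\mathcal H=1$, this implies ordinary list recovery. Indeed, if more than $L$ codewords had agreement at least $\alpha$ with fixed lists, the uniform distribution on them would violate the definition.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ such that the following holds. Let $R\in(0,1)$, $\varepsilon\in(0,1-R)$ and $\ell\ge1$. Then there are a finite alphabet $\Sigma$, depending only on $R$, $\varepsilon$ and $\ell$, and an explicit family of $\F_2$-linear codes $C\subseteq\Sigma^n$, with $n\to\infty$, such that:
\begin{enumerate}
\item $C$ has rate at least $R$;
\item $C$ is $(R+\varepsilon,\ell,L)$-quantum-proof, with $\log L\le(2/\varepsilon)^c\log^2(2\ell)$.
\end{enumerate}
Conversely, every $(\alpha,1,L)$-quantum-proof code of length $n$ has rate at most $\alpha+(1+\log L)/n$.
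\end{thm}

Three features of Theorem \ref{thm:main} deserve mention. First, the agreement threshold is optimal, and it improves on $\sqrt R$ already for $\ell=1$. Second, the threshold does not depend on $\ell$, whereas the Johnson bound says nothing once $\ell\ge1/R$. Third, $L$ depends neither on $n$ nor on $\dim\mathcal H$, so a constant number of bits of conditional min-entropy is enough to make a random symbol unpredictable.

\section{Code setup}\label{sec:setup}

The code has two layers. The outer layer lives on a family $\mathcal F$ of $p$-element subsets of $[n]$, called \emph{faces}. Fix an integer $r<p$. Pick a face uniformly at random, and let $u_0,u_1,\ldots,u_r$ be drawn from it uniformly without replacement. For $A\subseteq\{0,\ldots,r\}$, write $u_A=(u_j)_{j\in A}$.

\begin{Ass}[Mixing]\label{ass:mix}
(i) Every $v\in[n]$ lies in exactly $m$ faces. (ii) For all disjoint $A_0,A_1,A_2\subseteq\{0,\ldots,r\}$, and conditionally on any value of $u_{A_0}$, the maximal correlation of $u_{A_1}$ and $u_{A_2}$ is at most $\lambda$.
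\end{Ass}

By part (i), each $u_j$ is uniform on $[n]$. The set $A_0$ in part (ii) may be empty. Such families exist with $p$ and $m$ independent of $n$. This is a standard consequence of high-dimensional expansion \citep[see][]{dd19}, which we derive in the appendix from the construction of \citet{ko23}.

\begin{Lemma}\label{lem:hdx}
For every $r\ge1$ and $\lambda\in(0,1)$ there are integers $p>r$ and $m$, and explicit families $\mathcal F$ with $n\to\infty$, that satisfy Assumption \ref{ass:mix}.
\end{Lemma}

Fix an integer $a$ with $2\le a\le p$. A \emph{check} is a pair $e=(f,U)$, where $f\in\mathcal F$ and $U\subseteq f$ has $a$ elements. We call $U$ the support of $e$. Each $v$ lies in the support of exactly $M=m\binom{p-1}{a-1}$ checks, so there are $nM/a$ checks in all.

Let $\F$ be a field of characteristic $2$ with at least $M$ elements. For each $v$, assign distinct points $\pi_{v,e}\in\F$ to the $M$ checks whose support contains $v$. The outer alphabet $\Gamma$ is the space of polynomials over $\F$ of degree less than $k=\lceil M/4\rceil$.

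\begin{Ass}[Distance]\label{ass:dist}
$C_0\subseteq\Gamma^n$ is an $\F_2$-linear code of rate at least $1-\beta$, in which distinct codewords differ in at least $\delta n$ positions, where $\delta\in(0,1]$.
\end{Ass}

We define the \emph{hashed parity code} as
\begin{equation}\label{eq:outer}
\Cout=\Big\{x\in C_0\;:\;\sum_{v\in U}x_v(\pi_{v,e})=0\ \text{ for every check } e=(f,U)\Big\}.
\end{equation}
Each check is one linear equation over $\F$, while $\dim_{\F}\Gamma^n=nk\ge nM/4$. Hence $\Cout$ has rate at least $1-\beta-4/a$, however large $M$ may be.

The second layer is the transformation of \citet{ael95}.

\begin{Ass}[Expansion]\label{ass:exp}
(i) A $D$-regular bipartite graph with two sides $[n]$ is given, whose normalized biadjacency matrix has second singular value at most $\mu$. (ii) For some $1\le b\le D$, an $\F_2$-linear map $\mathrm{Enc}:\Gamma\to\Lambda^D$ is given, with $|\Gamma|=|\Lambda|^b$, such that any $b$ coordinates of $\mathrm{Enc}(y)$ determine $y$.
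\end{Ass}

Given $x\in\Cout$, write the $D$ coordinates of $\mathrm{Enc}(x_v)$ on the $D$ edges at the left vertex $v$. Let $\widehat x_i\in\Sigma=\Lambda^D$ collect the values on the edges at the right vertex $i$. The final code is
\begin{equation}\label{eq:final}
C=\{\widehat x\;:\;x\in\Cout\}\subseteq\Sigma^n .
\end{equation}
The map $x\mapsto\widehat x$ is injective, so the rate of $C$ is $b/D$ times that of $\Cout$.

\section{List recovery}\label{sec:rec}

We start with two known tools, in the forms that we need. The first is the collision argument behind the leftover hash lemma \citep{ren05,tssr11}.

\begin{Lemma}\label{lem:hash}
Let $\rho$ be an ensemble on a finite set $\mathcal X$, and let $\omega$ be a random variable with finitely many values. For each $\omega$, let $h_\omega$ be a map on $\mathcal X$ and let $(E_{\omega,z})_z$ be an $\ell$-list over its range. If $\Prob(h_\omega(x)=h_\omega(x'))\le\gamma$ for all $x\ne x'$, then
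\[
\Big(\E\sum_x\tr(\rho_xE_{\omega,h_\omega(x)})\Big)^2\le\ell\,\big(\gs(\rho)+\gamma\big).
\]
\end{Lemma}

\begin{Rem}[The Johnson threshold]
Let $\omega$ be a random position and $h_\omega(x)=x_\omega$. For a code of relative distance $1-\gamma$, Lemma \ref{lem:hash} gives a constant guessing probability whenever $\alpha>\sqrt{\ell\gamma}$. The Singleton bound forces $\gamma\ge R-o(1)$, so this direct argument cannot go below $\sqrt{\ell R}$.
\end{Rem}

The second tool is a mean-square version of the theorem of \citet{dk70}.

\begin{Lemma}\label{lem:dk}
Let $X$ be a fixed self-adjoint operator, and let $Y$ be a random one with finitely many values. Suppose that $\E\Vert(Y-X)\xi\Vert^2\le\varsigma^2\Vert\xi\Vert^2$ for every fixed vector $\xi$. If $\zeta$ lies in the range of $\one[X\le s]$ and $\tau>0$, then
\[
\E\big\Vert\one[Y\ge s+\tau]\,\zeta\big\Vert^2\le(\varsigma/\tau)^2\Vert\zeta\Vert^2 .
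\]
The same holds with $\one[X\ge s]$ and $\one[Y\le s-\tau]$ in place of these two projections.
\end{Lemma}

Our first result concerns the outer code, at agreement close to one.

\begin{thm}\label{thm:outer}
Let $\ell\ge1$, and set
\[
\eta=\min\Big\{\frac{\delta}{56},\frac1{8a}\Big\},\qquad t=\Big\lceil\log_{3/2}\frac{48\ell}{\eta^2}\Big\rceil,\qquad r=(a-1)t,\qquad c_0=2^{-8}(4\ell)^{-2r}.
\]
Suppose that Assumption \ref{ass:mix} holds with this $r$ and with $\lambda=\eta c_0$, and that Assumption \ref{ass:dist} holds. Then the code $\Cout$ in \eqref{eq:outer} is $(1-\eta,\ell,8/c_0^2)$-quantum-proof.
\end{thm}

\begin{Rem}[Role of the short checks]
Neither the rate nor the tolerated error $\eta$ depends on $\ell$. A larger $\ell$ is absorbed by using more checks for each symbol. Each further check divides the collision probability by $4$, and so it halves an error amplitude. It also requires $a-1$ further guesses, which multiply the useful amplitude by at least $3/4$. The proof depends on the inequality $1/2<3/4$, and this is why the checks must involve few symbols compared with $1/\eta$.
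\end{Rem}

The next lemma treats the inner code. It turns lists for the symbols into a list for the message, whose size does not depend on the alphabets.

\begin{Lemma}\label{lem:inner}
Let $1\le b\le D$. Let $g_1,\ldots,g_D:\mathcal X\to\Sigma$ and $g:\mathcal X\to\Gamma$ be maps between finite sets, such that $g(x)=g(x')$ whenever $g_j(x)=g_j(x')$ for at least $b$ indices $j$. For $\theta\in(0,1)$, set
\[
K=\big\lceil D\big(2D+\ln(4/\theta)\big)\big\rceil,\qquad \ell'=(2/\theta)(D^2\ell)^K .
\]
Then, for all $\ell$-lists $(Q_{j,y})_{y\in\Sigma}$, $j\in[D]$, there is an $\ell'$-list $(P_z)_{z\in\Gamma}$ such that, for every $x\in\mathcal X$,
\[
I-P_{g(x)}\preceq\theta I+2\cdot\one\Big[\sum_{j=1}^DQ_{j,g_j(x)}<b\Big].
\]
\end{Lemma}

This lets us pass from agreement close to one to agreement close to $b/D$.

\begin{thm}\label{thm:ael}
Let $\tau,\eta\in(0,1)$ and $\alpha=b/D+2\tau\le1$. Suppose that Assumption \ref{ass:exp} holds with $\mu\le\tau\sqrt\eta/4$. Let $\ell'$ be as in Lemma \ref{lem:inner} with $\theta=\eta/2$, and suppose that $\Cout$ is $(1-\eta,\ell',L_0)$-quantum-proof. Then the code $C$ in \eqref{eq:final} is $(\alpha,\ell,L)$-quantum-proof, where
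\[
L=L_0\,(\ell/\alpha^2)^d,\qquad d=\big\lceil\tau^{-1}\ln(4/\sqrt\eta)\big\rceil .
\]
\end{thm}

We close this section with three consequences of Definition \ref{def:qp}. They apply to the codes of Theorem \ref{thm:main}, with $\alpha=R+\varepsilon$ and constant $L$.

\begin{coroll}\label{cor}
Let $C\subseteq\Sigma^n$ be $(\alpha,\ell,L)$-quantum-proof.
\begin{enumerate}
\item \emph{(Output list.)} For all $\ell$-lists there are operators $Z_x\succeq0$, with $\sum_{x\in C}Z_x\preceq LI$, such that $\overline Q_x\preceq\alpha I+Z_x$ for every $x\in C$.
\item \emph{(Storage.)} If a uniformly random codeword is encoded into $s$ qubits, and some $\ell$-lists have agreement at least $\alpha$, then $s\ge\log|C|-\log L$.
\item \emph{(Condensing.)} Let $\gs(\rho)<1/L$, and put $\rho_{i,y}=\frac1n\sum_{x:\,x_i=y}\rho_x$. Then there are operators $0\preceq\widetilde\rho_{i,y}\preceq\sigma_i$ with
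\[
\sum_{i,y}\Vert\rho_{i,y}-\widetilde\rho_{i,y}\Vert_1\le3\sqrt\alpha,\qquad\sum_i\tr\sigma_i\le\alpha/\ell .
\]
\end{enumerate}
\end{coroll}

\begin{Rem}[Seed length]
Part 3 says that a random symbol has smooth min-entropy at least $\log(\ell/\alpha)$, given its position and the side information. Thus $(x,i)\mapsto x_i$ is a quantum-proof strong condenser. With $R=\varepsilon=\alpha/2$, its seed length is at most
\[
\log\frac{\text{input length}}{\text{output length}}+\log\frac1\alpha+1,
\]
for every fixed value of the output entropy. The bound obtained from almost universal hashing has an additional term $\log\ell$.
\end{Rem}

\section{Parameter selection}\label{sec:par}

The list size $\ell'$ passed to the outer code depends on $\eta$. The two layers can be combined because $\eta$ does not in turn depend on $\ell'$. Given $R$, $\varepsilon$ and $\ell$, we choose the constants in the following order.
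\begin{enumerate}
\item Set $\tau=\varepsilon/4$, $\beta=\varepsilon/8$ and $a=\lceil4/\beta\rceil$. For all large $n$, concatenation gives explicit binary linear codes of length $n$, rate at least $1-\beta$ and relative distance at least $\delta=c_1\beta^3$, where $c_1>0$ is absolute \citep{zya71}. Define $\eta$ as in Theorem \ref{thm:outer}.
\item Let $D$ be the least even integer with $D\ge144/(\tau^2\eta)$, and set $b=\lfloor(R+\varepsilon/2)D\rfloor$. For all large $n$ there are explicit $D$-regular graphs on $n$ vertices whose nontrivial eigenvalues are at most $3\sqrt D$ in absolute value \citep{alo21}. Their bipartite double covers have $\mu\le3/\sqrt D\le\tau\sqrt\eta/4$.
\item Define $\ell'$ by Lemma \ref{lem:inner} with $\theta=\eta/2$. Define $t$, $r$, $c_0$ and $\lambda$ by Theorem \ref{thm:outer}, with $\ell'$ in place of $\ell$.
\item Take $\mathcal F$ from Lemma \ref{lem:hdx}. This fixes $M$, $k$ and the admissible lengths $n$.
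\item Let $s$ be the least integer with $2^s\ge\max\{M,D\}$, and take $\F=\F_{2^{bs}}$ and $\Lambda=\F_{2^{sk}}$. Identify $\Gamma$ with $\Lambda^b$ as a vector space over $\F_2$, and let $\mathrm{Enc}$ be a Reed--Solomon encoding of dimension $b$ and length $D$. Define $C_0$ by imposing on $\Gamma^n$ the parity checks of the binary code of step 1, which preserves its rate and distance.
\end{enumerate}

\begin{Rem}[Size of the alphabet]
No constant above depends on $n$, but the alphabet is very large. The complexes of \citet{ko23} over $\F_q$ have $m=q^{O(p^3)}$, and our choices make $|\Sigma|$ triply exponential in $(2/\varepsilon)^{O(1)}\log^2(2\ell)$.
\end{Rem}

\section{Conclusions}\label{sec:concl}

We have shown that the optimal trade-off between rate and agreement in list recovery survives arbitrary quantum side information. It is attained by explicit codes with constant alphabet size and constant output list size.

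The result is information-theoretic: it shows that a measurement guessing the codeword exists, but it does not give an efficient one. Our bounds on $|\Sigma|$ and $L$ are also much weaker than the classical ones. We do not know whether random codes or folded Reed--Solomon codes attain capacity in the sense of Definition \ref{def:qp}.

\appendix

\section{Proofs}\label{app}

We often represent an ensemble on a set $\mathcal X$ by a vector. Let $\mathcal K$ be the space of families $\psi=(\psi_x)_{x\in\mathcal X}$ of operators on $\mathcal H$, with inner product $\langle\phi,\psi\rangle=\sum_x\tr(\phi_x^*\psi_x)$. A unit vector $\psi$ defines the ensemble $\rho_x=\psi_x\psi_x^*$, and every ensemble arises in this way. We write $\gs(\psi)$ for the maximum that defines $\gs(\rho)$, also when $\psi$ is not a unit vector. Given lists for a code, define self-adjoint operators on $\mathcal K$ by
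\[
(\bQ_i\psi)_x=Q_{i,x_i}\psi_x,\qquad\bQ=\frac1n\sum_{i=1}^n\bQ_i .
\]
Then $0\preceq\bQ_i\preceq I$, and the agreement equals $\langle\psi,\bQ\psi\rangle$. We also use repeatedly that every $\ell$-list satisfies $\sum_yQ_y^2\preceq\ell I$.

\paragraph{Proof of Lemma \ref{lem:hdx}}

We use the following theorem of \citet{ko23}. For every $p\ge3$ and every prime power $q>(p-2)^2$, there are an integer $m$ and explicit families $\mathcal F$ of $p$-subsets of $[n]$, with $n\to\infty$, having two properties. First, every vertex lies in exactly $m$ faces. Second, fix any subset of a face with at most $p-2$ elements, choose a uniform face containing it, and draw two further distinct vertices $u,u'$ of that face. Then the reversible Markov operator of the pair $(u,u')$ has second largest eigenvalue at most $1/(\sqrt q-p+2)$.

Put $\gamma=\lambda/r$. Choose $p\ge r+1/\gamma$, and then choose $q$ so that the eigenvalue bound is at most $\gamma$. Condition on $j\le r-1$ of the variables $u_0,\ldots,u_r$. The other $p-j$ vertices of the face, listed in random order, are exchangeable. For a real function $g$, expanding the square of the sum of $g$ over these vertices gives
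\[
0\le\E\,g(u)^2+(p-j-1)\,\E\,g(u)g(u').
\]
So the least eigenvalue is at least $-1/(p-r)\ge-\gamma$. It follows that any two of $u_0,\ldots,u_r$ have maximal correlation at most $\gamma$, conditionally on any set of the others.

We now use a general observation. Suppose that, for each $j\le s$, the variables $U$ and $V_j$ have maximal correlation at most $\gamma'$ conditionally on $V_{<j}=(V_1,\ldots,V_{j-1})$. Orthogonality of martingale increments gives
\[
\Var\big(\E[g(U)\mid V_{\le s}]\big)=\sum_{j=1}^s\E\Var\big(\E[g(U)\mid V_{\le j}]\;\big|\;V_{<j}\big)\le s\gamma'^2\Var(g(U)).
\]
Apply this first with $U$ a single variable and with the $V_j$ running through $u_{A_1}$. Under any conditioning on other variables, $u_{A_1}$ and a single further variable then have maximal correlation at most $\sqrt r\,\gamma$. Apply it again with $U=u_{A_1}$ and with the $V_j$ running through $u_{A_2}$. The resulting bound is $r\gamma=\lambda$. \qed

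\paragraph{Proof of Lemma \ref{lem:hash}}

Let $\sigma=\sum_x\rho_x$, with inverses taken on its support, and let $\rho_{\omega,z}=\sum_{x:\,h_\omega(x)=z}\rho_x$. We have
\[
\tr(\rho_{\omega,z}E_{\omega,z})=\tr\big[(\sigma^{-1/4}\rho_{\omega,z}\sigma^{-1/4})(\sigma^{1/4}E_{\omega,z}\sigma^{1/4})\big].
\]
By the Cauchy--Schwarz inequality, the square in the statement is at most
\[
\Big(\E\sum_z\tr(\sigma^{1/2}E_{\omega,z}\sigma^{1/2}E_{\omega,z})\Big)\Big(\sum_{x,x'}\Prob\big(h_\omega(x)=h_\omega(x')\big)\,w_{xx'}\Big),
\]
where $w_{xx'}=\tr(\sigma^{-1/2}\rho_x\sigma^{-1/2}\rho_{x'})$. The first factor is at most $\E\sum_z\tr(\sigma E_{\omega,z})\le\ell$. The numbers $w_{xx'}$ are nonnegative and sum to $1$. Moreover $\sum_xw_{xx}\le\gs(\rho)$, because the operators $\sigma^{-1/2}\rho_x\sigma^{-1/2}$ sum to at most $I$. So the second factor is at most $\gs(\rho)+\gamma$. \qed

\paragraph{Proof of Lemma \ref{lem:dk}}

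Subtracting $sI$ from both operators, we may take $s=0$. Let $\Pi=\one[Y\ge\tau]$. For $w\ge0$ we have $\Vert\Pi e^{-wY}\Vert\le e^{-w\tau}$ and $\Vert e^{wX}\zeta\Vert\le\Vert\zeta\Vert$. Differentiating $\Pi e^{-wY}e^{wX}\zeta$ in $w$ and integrating gives
\[
\Pi\zeta=\int_0^\infty\Pi e^{-wY}(Y-X)e^{wX}\zeta\,dw .
\]
The vector $e^{wX}\zeta$ is not random. Hence Minkowski's inequality yields
\[
(\E\Vert\Pi\zeta\Vert^2)^{1/2}\le\int_0^\infty e^{-w\tau}\varsigma\Vert\zeta\Vert\,dw=\varsigma\Vert\zeta\Vert/\tau .
\]
The second statement follows on changing the signs of $X$ and $Y$. \qed

\paragraph{Proof of Theorem \ref{thm:outer}}

Let $\psi$ be a unit vector, and let $(Q_{v,y})_{y\in\Gamma}$, $v\in[n]$, be $\ell$-lists with $\langle\psi,\bQ\psi\rangle\ge1-\eta$. Put $\kappa=(1-2\eta)^r$. Since $(1-2\eta)^{a-1}\ge1-2\eta a\ge3/4$, we have $\kappa\ge(3/4)^t\ge2^{-r}$. The choices of $t$ and $\lambda$ then give
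\begin{equation}\label{eq:const}
\frac{3\ell\,2^{-t}}{\eta}\le\frac{\eta\kappa}{16},\qquad\lambda\le\frac{\eta\kappa}{16},\qquad r\lambda\le\frac\kappa8,\qquad2\lambda\le4^{-t}.
\end{equation}
Write $J=(u_1,\ldots,u_r)$, and split it into $t$ consecutive blocks $B_1,\ldots,B_t$ of $a-1$ vertices each.

\medskip\noindent\emph{Step 1: the checks hash each symbol.}
Given $u_0=v$ and $J$, call $y,y'\in\Gamma$ \emph{equivalent} if $y(\pi_{v,e})=y'(\pi_{v,e})$ for every check $e$ whose support is one of the sets $\{v\}\cup B_j$. By \eqref{eq:outer}, for $x\in\Cout$ the class of $x_v$ is determined by $x_{u_1},\ldots,x_{u_r}$.

Fix $v$ and $y\ne y'$, and condition on $u_0=v$. Let $\chi_j$ be the indicator that $y(\pi_{v,e})=y'(\pi_{v,e})$ for all checks $e$ with support $\{v\}\cup B_j$. It is a function of $B_j$. The sampled face, paired with $\{v\}\cup B_j$, is uniform among the $M$ checks at $v$. Since $y-y'$ has at most $k-1<M/4$ roots, $\E\chi_j\le1/4$. Assumption \ref{ass:mix}(ii) with $A_0=\{0\}$ gives
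\[
\E[\chi_1\cdots\chi_j]\le\tfrac14\E[\chi_1\cdots\chi_{j-1}]+\lambda .
\]
By induction and \eqref{eq:const},
\begin{equation}\label{eq:coll}
\Prob(y\text{ and }y'\text{ are equivalent}\mid u_0=v)\le4^{-t}+2\lambda\le2\cdot4^{-t}.
\end{equation}

\medskip\noindent\emph{Step 2: trimming the lists.}
For given $v$, $J$ and $y$, let $T$ be the sum of $Q_{v,y'}$ over all $y'\ne y$ equivalent to $y$. Define
\[
\Theta=\one[Q_{v,y}+T<1+\eta],\qquad G_{v,J,y}=\Theta\,Q_{v,y}\,\Theta .
\]
The operator $Q_{v,y}+T$ is the sum over the whole class of $y$, so $\Theta$ depends on $y$ only through its class. Therefore $0\preceq G_{v,J,y}\preceq I$, and for every class $\mathcal Y$,
\begin{equation}\label{eq:class}
\sum_{y\in\mathcal Y}G_{v,J,y}^2\preceq\sum_{y\in\mathcal Y}G_{v,J,y}\preceq(1+\eta)I .
\end{equation}

Fix $v$ and $y$, and condition on $u_0=v$. We have $T^2\preceq\ell T$, so \eqref{eq:coll} gives $\E T^2\preceq2\ell^24^{-t}I$. Apply Lemma \ref{lem:dk} with $X=Q_{v,y}\preceq I$ and $Y=X+T$. For every fixed $\xi\in\mathcal H$ it gives
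\[
\E\Vert(I-\Theta)\xi\Vert^2\le2\ell^24^{-t}\eta^{-2}\Vert\xi\Vert^2 .
\]
Now $Q_{v,y}-G_{v,J,y}=(I-\Theta)Q_{v,y}+\Theta Q_{v,y}(I-\Theta)$. Using the last bound for $\xi$ and for $Q_{v,y}\xi$, and then \eqref{eq:const}, we obtain
\begin{equation}\label{eq:trim}
\big(\E\Vert(G_{v,J,y}-Q_{v,y})\xi\Vert^2\big)^{1/2}\le\frac{3\ell\,2^{-t}}\eta\Vert\xi\Vert\le\frac{\eta\kappa}{16}\Vert\xi\Vert .
\end{equation}

We now remove the conditioning. Define operators on $\mathcal K$ by $(\bG_{v,J}\xi)_x=G_{v,J,x_v}\xi_x$ and $\bG_J=\E[\bG_{u_0,J}\mid J]$, so that $0\preceq\bG_J\preceq I$. For fixed $\xi\in\mathcal K$,
\[
(\bG_J-\bQ)\xi=\E\big[(\bG_{u_0,J}-\bQ_{u_0})\xi\mid J\big]+\big(\E[\bQ_{u_0}\xi\mid J]-\bQ\xi\big).
\]
We bound the first term by Jensen's inequality and by \eqref{eq:trim}, applied to each column of each $\xi_x$. We bound the second by \eqref{eq:mix} and \eqref{eq:const}. The result is
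\begin{equation}\label{eq:close}
\big(\E\Vert(\bG_J-\bQ)\xi\Vert^2\big)^{1/2}\le\frac{\eta\kappa}8\Vert\xi\Vert .
\end{equation}

\medskip\noindent\emph{Step 3: guessing the symbols on $J$ leaves a useful state.}
Let $\zeta=\one[\bQ\ge1-2\eta]\psi$. Markov's inequality gives $\Vert\zeta\Vert^2\ge1/2$, and hence $\langle\zeta,\bQ^r\psi\rangle\ge\kappa/2$.

Put $\phi_0=\psi$ and $\phi_j=\bQ_{u_j}\phi_{j-1}$ for $1\le j\le r$. These vectors have norm at most $1$, and $\phi_{j-1}$ is a function of $u_1,\ldots,u_{j-1}$. For a fixed unit vector $\xi$, apply \eqref{eq:mix} to $g(u_j)=\bQ_{u_j}\xi$. It gives
\[
\big|\langle\xi,\E\phi_j-\bQ\,\E\phi_{j-1}\rangle\big|=\big|\E\langle(\bQ_{u_j}-\bQ)\xi,\phi_{j-1}\rangle\big|\le\lambda .
\]
Thus $\Vert\E\phi_r-\bQ^r\psi\Vert\le r\lambda\le\kappa/8$, and so $|\E\langle\zeta,\phi_r\rangle|\ge3\kappa/8$.

Let $\Pi_J=\one[\bG_J>1-3\eta]$. By \eqref{eq:close} and Lemma \ref{lem:dk}, $\E\Vert(I-\Pi_J)\zeta\Vert\le\kappa/8$. Since $|\langle\zeta,\phi_r\rangle|\le\Vert\Pi_J\phi_r\Vert+\Vert(I-\Pi_J)\zeta\Vert$, we conclude that
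\begin{equation}\label{eq:overlap}
\E\Vert\Pi_J\phi_r\Vert\ge\kappa/4 .
\end{equation}

\medskip\noindent\emph{Step 4: reading many further symbols.}
Let $N\ge1$. Given $J$, draw $v_1,\ldots,v_N$ independently from the conditional law of $u_0$, and put $\omega=(J,v_1,\ldots,v_N)$. The conditional mean of $\bG_{v_N,J}\cdots\bG_{v_1,J}\phi_r$ given $J$ is $\bG_J^N\phi_r$. By Jensen's inequality and \eqref{eq:overlap},
\begin{equation}\label{eq:signal}
\E\Vert\bG_{v_N,J}\cdots\bG_{v_1,J}\phi_r\Vert^2\ge\E\Vert\bG_J^N\phi_r\Vert^2\ge(1-3\eta)^{2N}\kappa^2/16 .
\end{equation}

Define $h_\omega(x)=(x_{u_1},\ldots,x_{u_r},x_{v_1},\ldots,x_{v_N})$. For $z=(w_1,\ldots,w_r,y_1,\ldots,y_N)$ in $h_\omega(\Cout)$, let
\[
W_{\omega,z}=G_{v_N,J,y_N}\cdots G_{v_1,J,y_1}\,Q_{u_r,w_r}\cdots Q_{u_1,w_1}.
\]
By Step 1, once $w_1,\ldots,w_r$ are fixed, each $y_j$ is confined to a single equivalence class for $(v_j,J)$. To bound $\sum_zW_{\omega,z}^*W_{\omega,z}$ from above, we let each $y_j$ range freely over its class. We sum over $y_N,\ldots,y_1$ using \eqref{eq:class}, and then over $w_r,\ldots,w_1$. This gives
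\[
\sum_zW_{\omega,z}^*W_{\omega,z}\preceq(1+\eta)^N\ell^rI .
\]
So the operators $E_{\omega,z}=(1+\eta)^{-N}\ell^{-r}W_{\omega,z}^*W_{\omega,z}$ form a $1$-list. The left side of \eqref{eq:signal} equals $\E\sum_x\tr(\rho_xW_{\omega,h_\omega(x)}^*W_{\omega,h_\omega(x)})$. We also have $(1-3\eta)^4(1+\eta)^{-2}\ge1-14\eta\ge1-\delta/4$ and $\kappa^4\ge4^{-2r}$. Therefore
\begin{equation}\label{eq:succ}
\Big(\E\sum_x\tr(\rho_xE_{\omega,h_\omega(x)})\Big)^2\ge c_0\,\nu,\qquad\nu=(1-\delta/4)^N .
\end{equation}

\medskip\noindent\emph{Step 5: these symbols determine the codeword.}
Distinct codewords $x,x'$ agree on a set $V\subseteq[n]$ of density at most $1-\delta$. By \eqref{eq:mix} and Chebyshev's inequality, $\Prob(u_0\in V\mid J)$ exceeds $1-\delta/2$ with probability at most $4\lambda^2/\delta^2\le c_0^2/16$. Hence
\[
\Prob\big(h_\omega(x)=h_\omega(x')\big)\le(1-\delta/2)^N+c_0^2/16\le\nu^2+c_0^2/16 .
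\]
Choose the least $N$ with $\nu\le c_0/2$, so that $\nu\ge3c_0/8$. Lemma \ref{lem:hash} and \eqref{eq:succ} give
\[
\gs(\rho)\ge\nu(c_0-\nu)-\frac{c_0^2}{16}\ge\frac{3c_0^2}{16}-\frac{c_0^2}{16}=\frac{c_0^2}8,
\]
as claimed. \qed

\paragraph{Proof of Lemma \ref{lem:inner}}

Call a word $\mathbf j=(j_1,\ldots,j_K)\in[D]^K$ \emph{rich} if it has at least $b$ distinct letters. For $\mathbf y\in\Sigma^K$, put $Q_{\mathbf j,\mathbf y}=Q_{j_K,y_K}\cdots Q_{j_1,y_1}$. For rich $\mathbf j$, say that $(\mathbf j,\mathbf y)$ \emph{points to} $z\in\Gamma$ if some $x\in\mathcal X$ has $g(x)=z$ and $g_{j_s}(x)=y_s$ for all $s$. By hypothesis, each pair points to at most one $z$. Define
\[
Y_z=2D^K\sum_{(\mathbf j,\mathbf y)\text{ pointing to }z}Q_{\mathbf j,\mathbf y}^*Q_{\mathbf j,\mathbf y}.
\]
For each word, $\sum_{\mathbf y}Q_{\mathbf j,\mathbf y}^*Q_{\mathbf j,\mathbf y}\preceq\ell^KI$. Hence $\sum_zY_z\preceq2(D^2\ell)^KI$.

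Fix $x$, and write $X_j=Q_{j,g_j(x)}$, $S=\sum_jX_j$ and $\Pi=\one[S\ge b]$. Expand $S^K=W+W'$, where $W$ collects the rich words and $W'$ the others. There are at most $D^K$ rich words, so the Cauchy--Schwarz inequality gives $2W^*W\preceq Y_{g(x)}$.

By inclusion--exclusion, the words whose set of letters is exactly $A$ contribute
\[
\sum_{B\subseteq A}(-1)^{|A\setminus B|}\Big(\sum_{j\in B}X_j\Big)^K .
\]
If $|A|\le b-1$, each term has norm at most $(b-1)^K$. There are $3^D$ pairs $B\subseteq A\subseteq[D]$, so $\Vert W'\Vert\le3^D(b-1)^K$. It follows that
\[
\Pi\preceq b^{-2K}S^{2K}\preceq2W^*W+2\cdot9^D(1-1/b)^{2K}I\preceq Y_{g(x)}+(\theta/2)I,
\]
where we used $(1-1/b)^{2K}\le e^{-2K/D}\le e^{-4D}\theta/4$.

Finally, put $P_z=Y_z(Y_z+\theta I)^{-1}$. Then $0\preceq P_z\preceq I$ and $\sum_zP_z\preceq\theta^{-1}\sum_zY_z\preceq\ell'I$. Since inversion reverses the order of positive definite operators,
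\[
I-P_{g(x)}=\theta\,(Y_{g(x)}+\theta I)^{-1}\preceq\theta\,\big(\Pi+(\theta/2)I\big)^{-1}\preceq\theta I+2(I-\Pi),
\]
which is the required bound. \qed

\paragraph{Proof of Theorem \ref{thm:ael}}

We index the codewords $\widehat x\in C$ by $x\in\Cout$. Let $\psi$ be a unit vector, and let $(Q_{i,y})_{y\in\Sigma}$, $i\in[n]$, be $\ell$-lists with $\langle\psi,\bQ\psi\rangle\ge\alpha$.

We first show that
\begin{equation}\label{eq:gsQ}
\gs(\bQ\xi)\le\ell\,\gs(\xi)\qquad\text{for every }\xi\in\mathcal K .
\end{equation}
Let $E_x\succeq0$ with $\sum_xE_x\preceq I$. By convexity, and after grouping the codewords by their $i$th symbol,
\[
\sum_x\overline Q_{\widehat x}E_x\overline Q_{\widehat x}\preceq\frac1n\sum_i\sum_yQ_{i,y}\Big(\sum_{x:\,\widehat x_i=y}E_x\Big)Q_{i,y}\preceq\ell I .
\]
So the operators $\ell^{-1}\overline Q_{\widehat x}E_x\overline Q_{\widehat x}$ are admissible in the definition of $\gs(\xi)$, which proves \eqref{eq:gsQ}.

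Jensen's inequality gives $\Vert\bQ^d\psi\Vert\ge\alpha^d$. Put
\[
\phi=\bQ^d\psi/\Vert\bQ^d\psi\Vert,\qquad\zeta=\one[\bQ\ge\alpha-\tau]\,\phi .
\]
Then
\begin{equation}\label{eq:filter}
\gs(\phi)\le(\ell/\alpha^2)^d\gs(\psi),\qquad\Vert\phi-\zeta\Vert\le(1-\tau/\alpha)^d\le\sqrt\eta/4 .
\end{equation}

For a left vertex $v$, let $\bY_v$ be the average of $\bQ_i$ over its $D$ neighbours. For uniform $v$, Assumption \ref{ass:exp}(i), applied to the function $i\mapsto\bQ_i\xi$, gives $\E\Vert(\bY_v-\bQ)\xi\Vert^2\le\mu^2\Vert\xi\Vert^2$. Since $\alpha-\tau=b/D+\tau$, Lemma \ref{lem:dk} gives $\E\Vert\one[\bY_v<b/D]\zeta\Vert^2\le\mu^2/\tau^2\le\eta/16$. Together with \eqref{eq:filter}, this yields
\[
\E\big\Vert\one[\bY_v<b/D]\,\phi\big\Vert^2\le\eta/4 .
\]

The symbols of $\widehat x$ at any $b$ neighbours of $v$ determine $x_v$. We may therefore apply Lemma \ref{lem:inner} with $\mathcal X=\Cout$, with $g(x)=x_v$, and with $g_j(x)$ the symbol of $\widehat x$ at the $j$th neighbour of $v$. This gives an $\ell'$-list $(P_{v,z})_{z\in\Gamma}$ for each $v$. The agreement of these lists with $\phi$, regarded as an ensemble on $\Cout$, is at least
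\[
1-\theta-2\,\E\big\Vert\one[\bY_v<b/D]\,\phi\big\Vert^2\ge1-\eta .
\]
Hence $\gs(\phi)\ge1/L_0$, and \eqref{eq:filter} gives $\gs(\psi)\ge1/L$. \qed

\paragraph{Proof of Theorem \ref{thm:main}}

Take the parameters of Section \ref{sec:par}. All the ingredients are explicit and $\F_2$-linear, so a generator matrix of $C$ is obtained by linear algebra. Since $D\ge4/\varepsilon$, we have $R+\varepsilon/4\le b/D\le R+\varepsilon/2$. The outer code has rate at least $1-2\beta=1-\varepsilon/4$. Thus $C$ has rate at least $(R+\varepsilon/4)(1-\varepsilon/4)\ge R$.

By Theorem \ref{thm:outer}, $\Cout$ is $(1-\eta,\ell',L_0)$-quantum-proof with $L_0=2^{19}(4\ell')^{4r}$. By Theorem \ref{thm:ael}, $C$ is $(\alpha,\ell,L)$-quantum-proof, where $\varepsilon/2\le\alpha=b/D+2\tau\le R+\varepsilon$. Each of $a$, $1/\eta$, $D$, $K$ and $d$ is at most a fixed power of $2/\varepsilon$. Hence $\log\ell'$ and $r$ are both at most $(2/\varepsilon)^{O(1)}\log(2\ell)$, and the bound on $\log L$ follows.

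For the converse, let $C$ be $(\alpha,1,L)$-quantum-proof. The claim is clear if $|C|\le L$. Otherwise, let $j\ge0$ be the largest integer with $|C|>L|\Sigma|^j$. More than $L$ codewords share their first $j$ symbols. The uniform distribution on them, with no side information, has guessing probability below $1/L$, and it has agreement at least $j/n$ with a fixed word. So $j<\alpha n$. Since $|C|\le L|\Sigma|^{j+1}$, the rate is at most $(j+1+\log L)/n\le\alpha+(1+\log L)/n$. \qed

\paragraph{Proof of Corollary \ref{cor}}

Agreement never exceeds $1$, so Definition \ref{def:qp} gives $\ag(\rho,Q)\le\alpha+L\gs(\rho)$ for every $\rho$. Equivalently,
\[
\max_\rho\ \min_Z\ \sum_x\tr\big(\rho_x(\overline Q_x-Z_x)\big)\le\alpha,
\]
where $Z$ ranges over the families with $Z_x\succeq0$ and $\sum_xZ_x\preceq LI$. Both domains are compact and convex, and the function is affine in each variable. By the minimax theorem, a single $Z$ works for all $\rho$. This proves part 1.

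In part 2 we have $\rho_x\preceq I/|C|$, and so $\gs(\rho)\le2^s/|C|$, as in \citet{nay99}. The claim follows from $\gs(\rho)\ge1/L$.

For part 3, the maximum of $\sum_{i,y}\tr(\rho_{i,y}Q_{i,y})$ over all $\ell$-lists is less than $\alpha$. This semidefinite program is strictly feasible. By duality, there are $\sigma_i\succeq0$ and $\Delta_{i,y}\succeq0$ with
\[
\rho_{i,y}\preceq\sigma_i+\Delta_{i,y},\qquad\ell\sum_i\tr\sigma_i+\sum_{i,y}\tr\Delta_{i,y}\le\alpha .
\]
We now follow the smoothing argument of \citet{dr09}. Fix $(i,y)$ and drop the indices. The operator $V=\sigma^{1/2}(\sigma+\Delta)^{-1/2}$ is a contraction, and $\widetilde\rho=V\rho V^*\preceq\sigma$. In the Hilbert--Schmidt norm,
\[
\Vert(I-V)\rho^{1/2}\Vert^2\le\tr\big[(2I-V-V^*)(\sigma+\Delta)\big]=2\tr(\sigma+\Delta)-2\tr\big[\sigma^{1/2}(\sigma+\Delta)^{1/2}\big]\le2\tr\Delta .
\]
Hence $\Vert\rho-\widetilde\rho\Vert_1\le2(2\tr\rho\,\tr\Delta)^{1/2}$. Summing over $(i,y)$ and applying the Cauchy--Schwarz inequality bounds the total by $2\sqrt{2\alpha}\le3\sqrt\alpha$. \qed

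\end{document}
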